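\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\re}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{Non-uniqueness of smooth solutions for the compressible Euler
equations with increasing pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the barotropic Euler system in dimension $d\geq2$, away from
vacuum. A smooth solution is known to be determined by its initial
data when the derivative $p'$ of the pressure is positive and
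Lipschitz continuous.

We prove that uniqueness fails as soon as either assumption is
slightly weakened. We construct a strictly increasing pressure of
class $C^\infty$, with $p'$ vanishing at one density, for which a
smooth compactly supported perturbation of a constant state launches
infinitely many $C^\infty$ solutions. We also obtain infinitely many
$C^\infty$ solutions with the same data when $p'$ is positive and
H\"older continuous with every exponent less than one. No external
force is used.

\bigskip
\noindent{\bf Mathematics Subject Classification 2020:}
35Q31, 35A02, 35L65, 35L80.
\end{abstract}

\section{Introduction}

The motion of an inviscid barotropic fluid is governed by the system
\begin{equation}\label{euler}
\rho_t+\dv(\rho u)=0,\qquad
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)=0
\qquad\text{in }[0,T_0]\times\re^d,
\end{equation}
with initial conditions
\begin{equation}\label{data}
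\rho(0,x)=\rho_0(x),\qquad u(0,x)=u_0(x).
\end{equation}
The system is strictly hyperbolic, in the sense that the sound speed
is positive, where $p'>0$, and weakly hyperbolic where $p'=0$.
Thermodynamic stability asks only that $p$ be strictly increasing. It
allows $p'$ to vanish at one density, as happens on the critical
isotherm of a real fluid.

The literature on uniqueness that concerns us falls into four groups.
\begin{enumerate}
\renewcommand{\labelenumi}{(\Alph{enumi})}
\item \emph{Uniqueness for regular pressure laws}. If $p$ is regular
and $p'>0$, classical solutions are unique (\textsc{J.~Serrin}
\cite{serrin}). \textsc{C.~Dafermos} \cite{daf} and
\textsc{R.~DiPerna} \cite{dip} proved that they are unique even among
entropy solutions. This principle has been extended to measure-valued
solutions \cite{bds} and to flows with vacuum \cite{gjw}; see the
survey \cite{wied}.

\item \emph{Uniqueness for general pressure laws, with viscosity}. For
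the compressible Navier--Stokes system, \textsc{E.~Feireisl}
\cite{fei} proved weak-strong uniqueness when $p$ is a smooth
compactly supported perturbation of $\rho^\gamma$, with no sign
condition on $p'$. \textsc{N.~Chaudhuri} \cite{cha} allowed Lipschitz
perturbations. It is pointed out in \cite{fei} that the method does
not extend to \eqref{euler}.

\item \emph{Non-uniqueness of irregular solutions}. Entropy solutions
of \eqref{euler} are not unique \cite{ds,cdk}. This can happen with
smooth data, after a singularity has formed \cite{ckms}, and within
the class of continuous solutions \cite{gk}. In these results
uniqueness is never lost while a smooth solution exists.

\item \emph{Non-uniqueness of smooth solutions for other equations}.
\textsc{F.~Colombini}, \textsc{E.~Jannelli} and \textsc{S.~Spagnolo}
\cite{cjs87} found linear equations
$v_{tt}-c(t)v_{xx}+b(t,x)v=0$, with $c$ degenerate or H\"older
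continuous, whose Cauchy problem has more than one solution. The
coefficient $b$ is built together with the solution.
\textsc{G.~M\'etivier} \cite{met} showed that Holmgren's theorem fails
for suitable nonlinear analytic systems.
\end{enumerate}

These results leave open the question whether a smooth solution of
\eqref{euler} is determined by its data when the pressure is merely
strictly increasing. We know of no previous example of two smooth
solutions with positive density and the same data.

We answer the question in the negative for every $d\geq2$. Problem
\eqref{euler}, \eqref{data} can have infinitely many $C^\infty$
solutions in each of the following situations.
\begin{itemize}
\item The derivative $p'$ is positive, and $\alpha$-H\"older
continuous for every $\alpha<1$ (Theorem~\ref{thm:sh}). Thus in (A)
the Lipschitz continuity of $p'$ cannot be replaced by any H\"older
condition.
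\item The pressure is $C^\infty$, and $p'>0$ except at one density
(Theorem~\ref{thm:wh}). Here $\rho_0\equiv1$ and $u_0$ has compact
support. Thus (B) is false without viscosity, even for increasing
pressures and smooth solutions.
\end{itemize}

We perturb a flow in which the gas is compressed uniformly. Sound
waves in this flow obey, to first order, the equation
$\sigma_{ss}=c(s)\Delta\sigma$. Since the density is monotone in time,
we may prescribe $c$ and recover $p$ from it. This way of turning a
time dependent coefficient into an autonomous nonlinearity was used by
\textsc{M.~Ghisi} and \textsc{M.~Gobbino} \cite{gg} for Kirchhoff
equations. We let $c$ oscillate on a sequence of intervals shrinking
to $s=0$, as in the examples of \textsc{F.~Colombini}, \textsc{E.~De
Giorgi} and \textsc{S.~Spagnolo} \cite{dgcs,cs}, so that each interval
amplifies one band of frequencies.

The linear equation still has uniqueness, because it does not couple
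different frequencies. The main point is to show that the nonlinear
terms of \eqref{euler}, which we are not free to design, supply the
coupling. A virial identity with a favorable sign forces every
concentrated sound wave to emit a much longer wave, of size comparable
to its energy. We then wait until the short wave has dispersed, which
requires $d\geq2$, and we amplify the long one. Transfers from high to
low frequencies also drive the non-uniqueness proved by
\textsc{M.~Coiculescu} and \textsc{S.~Palasek} \cite{cp} for the
Navier--Stokes equations, where however the data are not smooth.

Section~\ref{sec:prelim} recalls the classical theory and introduces
comoving variables. The results are stated in
section~\ref{sec:statements} and proved in section~\ref{sec:proofs}.
Appendix~\ref{app} contains the existence result that we use to obtain
compactly supported data.

\section{Preliminaries and classical results}\label{sec:prelim}

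\paragraph{Smooth solutions}
Let $p\in C^1((0,+\infty))$. A \emph{smooth solution} is a pair
$(\rho,u)$ of class $C^\infty$ in $[0,T_0]\times\re^d$, with $\rho>0$,
that satisfies \eqref{euler} pointwise. The relative energy method
\cite{daf,dip,wied} gives the following result.

\begin{thmbibl}[Uniqueness]\label{thm:A}
Assume that $p'$ is positive and locally Lipschitz continuous. If two
smooth solutions coincide at $t=0$ and outside a compact set, then
they coincide everywhere.
\end{thmbibl}

We use the standard theory of symmetric hyperbolic systems with smooth
coefficients \cite[Chapter~2]{majda}. Smooth compactly supported
perturbations of a constant state give a unique local smooth solution.
It can be continued as long as it stays bounded in $W^{1,\infty}$,
with values in a compact subset of the region of hyperbolicity. All
Sobolev norms are then controlled by this bound and by their initial
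values. Disturbances travel no faster than the characteristic speeds.
We also use Moser's product, composition and commutator estimates,
from the same reference.

We write $\|\cdot\|_p$ for the norm of $L^p(\re^d)$, and $B_R$ for the
closed ball of radius $R$ centered at the origin.

\paragraph{Comoving variables}
For every pressure law, the \emph{uniform compression}
\begin{equation}\label{unif}
\rho=(1-t)^{-d},\qquad u=-x/(1-t)
\end{equation}
solves \eqref{euler}. We describe the pressure by a continuous
function $c:(-1,+\infty)\to[0,+\infty)$, through
\begin{equation}\label{pc}
p'(\rho)=\rho^{2/d}\,c(\rho^{1/d}-1),\qquad p(1)=1.
\end{equation}
We apply the classical projective change of variables (see
\cite{serre})
\begin{equation}\label{change}
s=\frac{t}{1-t},\quad y=\frac{x}{1-t},\quad
\rho=(1+s)^d(1+\sigma),\quad u=-y+(1+s)v,
\end{equation}
and we set $m=(1+\sigma)v$ and $w=(\sigma,m)$. The material derivative
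becomes $(1+s)^2(\partial_s+v\cdot\nabla_y)$, and \eqref{euler}
becomes
\begin{equation}\label{sys}
\sigma_s+\dv m=0,\qquad m_s+c(s)\nabla\sigma+\dv S=0,
\end{equation}
where
\[
S=\frac{m\otimes m}{1+\sigma}+\Pi(s,\sigma)I,\qquad
\Pi(s,\sigma)=\int_0^\sigma\big(q(s,r)-c(s)\big)\,dr,
\]
\begin{equation}\label{q}
q(s,\sigma)=(1+\sigma)^{2/d}\,
c\big((1+s)(1+\sigma)^{1/d}-1\big).
\end{equation}
The flow \eqref{unif} corresponds to $w=0$. System \eqref{sys} is
symmetrizable hyperbolic where $q>0$, and it implies that
\begin{equation}\label{wave}
\sigma_{ss}-c(s)\Delta\sigma=\dv\dv S.
\end{equation}
We call $w$ \emph{radial} if $\sigma$ depends only on $(s,|y|)$ and
$m$ is $y$ times such a function. In this case $m$, $v$ and $\dv S$
are gradients.

\paragraph{Energy and virial}
Define $V(s,\sigma)$ by $V_{\sigma\sigma}=q/(1+\sigma)$ and
$V(s,0)=V_\sigma(s,0)=0$, and set
\[
E(s)=\int\Big(\frac{|m|^2}{2(1+\sigma)}+V(s,\sigma)\Big)dy,\qquad
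J(s)=\int y\cdot m\,dy.
\]
The functional $J$ is of the type used in \cite{sid}.

\begin{lemma}\label{lem:virial}
Let $w$ be a smooth solution of \eqref{sys}, with compact support in
$y$ and $\int\sigma\,dy=0$. Assume that $q$ is smooth along $w$. Then
\[
E'=\frac1{1+s}\int(d\Pi-2V)\,dy,\qquad J'=\int\tr S\,dy,\qquad
\big(J-(1+s)E\big)'=E.
\]
\end{lemma}

\begin{proof}
The usual energy computation gives $E'=\int V_s$. By \eqref{q} we have
$(1+s)q_s=d(1+\sigma)q_\sigma-2q$. Hence $(1+s)V_s=d\Pi-2V$, since the
two sides have the same second derivative in $\sigma$ and vanish to
second order at $\sigma=0$. The formula for $J'$ follows from
\eqref{sys} by integration by parts. Finally,
$\int\tr S=2E+\int(d\Pi-2V)=2E+(1+s)E'$.
\end{proof}

\section{Statements of the counterexamples}\label{sec:statements}

Our first result concerns the regularity assumed in
Theorem~\ref{thm:A}.

\begin{thm}[Strictly hyperbolic case]\label{thm:sh}
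For every $d\geq2$ there exist a pressure law $p$ and $T_0\in(0,1)$
such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $p'>0$ everywhere, $p\in C^{1,\alpha}_{\rm loc}((0,+\infty))$
for every $\alpha<1$, and $p$ is $C^\infty$ away from $\rho=1$;
\item problem \eqref{euler}, \eqref{data} with $\rho_0\equiv1$ and
$u_0(x)=-x$ has infinitely many smooth solutions;
\item these solutions coincide with \eqref{unif} for $|x|\geq1/2$.
\end{enumerate}
\end{thm}

Our second result concerns the positivity of $p'$.

\begin{thm}[Weakly hyperbolic case]\label{thm:wh}
For every $d\geq2$ there exist a pressure law $p$, a field
$u_0\in C_c^\infty(\re^d;\re^d)$, and $T_0>0$ such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $p\in C^\infty((0,+\infty))$, and $p'(\rho)>0$ for every
$\rho\neq1$;
\item problem \eqref{euler}, \eqref{data} with data $(1,u_0)$ has
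infinitely many smooth solutions;
\item these solutions coincide with the constant state $(1,0)$ outside
a fixed ball.
\end{enumerate}
\end{thm}

\begin{rmk}
For small $T_0$ the densities stay close to $1$. We may therefore
modify $p$ elsewhere so that $p(\rho)=\rho^\gamma$ outside $[1/2,2]$,
for any given $\gamma>1$. The pressure of Theorem~\ref{thm:wh} then
belongs to the class considered in \cite{fei}. By (iii), that theorem
also holds on a torus.
\end{rmk}

\begin{rmk}
Our solutions satisfy the local energy equality. In
Theorem~\ref{thm:wh} the flux is $C^\infty$, and the energy is a
$C^\infty$ strictly convex function of $(\rho,\rho u)$, whose Hessian
is singular only for $\rho=1$. So a smooth strictly convex entropy
does not guarantee uniqueness of smooth solutions of a system of
conservation laws.
\end{rmk}

\begin{rmk}
We do not treat $d=1$, analytic degenerate pressures, or the exact
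modulus of continuity of $p'$ at which uniqueness is lost.
\end{rmk}

Both theorems are deduced from the following statement about
\eqref{sys}.

\begin{prop}\label{prop:main}
Let $d\geq2$. In each of the two cases below there exist a coefficient
$c$, smooth and positive for $s\neq0$, a number $s_*>0$, and a radial
solution $w\in C^\infty([0,s_*]\times\re^d)$ of \eqref{sys} such that
$w(0)=0$, while for $s>0$ the function $w(s)$ is nonzero and supported
in $B_{3s}$.
\begin{itemize}
\item[{\rm(SH)}] $c\geq1/2$, and $c$ is $\alpha$-H\"older continuous
for every $\alpha<1$.
\item[{\rm(WH)}] $c\in C^\infty$, $c(0)=0$, and for every
$\vartheta\in(0,1)$ there exists $C_\vartheta$ such that
\begin{equation}\label{gevrey}
|c^{(r)}(s)|\leq C_\vartheta^r(r!)^4\,c(s)^{1-\vartheta}
\qquad\forall r\geq1,\ \forall s\in[-1/2,1/2].
\end{equation}
\end{itemize}
\end{prop}

\section{Proofs}\label{sec:proofs}

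In section~\ref{sec:constr} we define a family of coefficients, which
depend on the number $N_k$ of oscillations made in the $k$-th time
interval. Section~\ref{sec:est} contains estimates valid for the whole
family. In section~\ref{sec:ampl} we choose the $N_k$ and construct
solutions that start at a small positive time. The last two sections
conclude the proofs.

The letter $C$ denotes constants, also when they occur as exponents,
that depend only on $d$ and on the order of the derivatives involved.
The symbol $o(1)$ refers to the limit $k\to+\infty$, and is uniform in
all other parameters. We only consider indices $k\geq k_0$, with $k_0$
large enough.

\subsection{General construction}\label{sec:constr}

\paragraph{\emph{\textmd{The oscillating profile}}}
Fix a $\pi$-periodic function $f\geq0$ of Gevrey class $2$, which
vanishes near $\pi\mathbb Z$ and satisfies
$\int_0^\pi f(z)\sin^2z\,dz=\pi$. Set
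\[
b(\ep,z)=1-2\ep f(z)\sin2z-\ep f'(z)\sin^2z-\ep^2f(z)^2\sin^4z.
\]
This is a localized form of the coefficient of \cite{dgcs}; see also
\cite{cjs87}. The equation
\begin{equation}\label{hill}
\psi''+\nu^2b(\ep,z)\psi=0
\end{equation}
with $\nu=1$ has the solution $\sin z\cdot\exp(\ep\int_0^zf\sin^2)$.
For $\nu>0$, let $M(\ep,\nu)$ be the matrix that maps the value of
$(\psi,\psi'/\nu)$ at $z=0$ to its value at $z=\pi$. Its determinant
is $1$.

\begin{lemma}\label{lem:hill}
There exists $\ep_0>0$ such that for $0<\ep\leq\ep_0$ we have
$|b-1|\leq1/2$, and the following statements hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item $\|M(\ep,\nu)\|\leq\exp(C\ep\min\{\nu,1/\nu\})$. The propagator
of $(\psi,\psi'/\nu)$ between any two points of $[0,\pi]$ has norm at
most $C$.
\item The spectral radius of $M(\ep,\nu)$ attains its maximum over
$\nu>0$ at some $\nu\in[1/C,C]$. This maximum is $e^{\pi\mu}$, with
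$\ep\leq\mu\leq C\ep$.
\item $\|M(\ep,\nu)^j\|\leq C(1+j)e^{\pi\mu j}$ for all $\nu>0$ and
$j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X=\psi^2$ and $Y=(\psi'/\nu)^2$. We have
$|(X+Y)'|\leq C\ep\nu(X+Y)$, which proves (1) for $\nu\leq1$. For
$\nu\geq1$, set $\beta=b'/(2b^{3/2})$ and observe that
\[
\big(b^{1/2}X+b^{-1/2}Y+\nu^{-2}\beta\psi\psi'\big)'
=\nu^{-2}\beta'\psi\psi'.
\]
The quantity in parentheses is comparable to $X+Y$, and equal to it at
$z=0$ and $z=\pi$. The right-hand side is bounded by
$C\ep\nu^{-1}(X+Y)$. This proves (1). Statement (2) follows, because
$-e^{\pi\ep}$ is an eigenvalue for $\nu=1$. Statement (3) follows by
putting $M$ in triangular form with a unitary matrix.
\end{proof}

\paragraph{\emph{\textmd{Parameters}}}
Let $\Lambda_k=\exp(k!)$, so that $\Lambda_{k+1}=\Lambda_k^{k+1}$, and
let $\kappa_k=1/\Lambda_{k+3}$. We set
\[
\begin{array}{llll}
\delta_k=1,& s_k=\Lambda_k^{-1/\sqrt k},&
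\ep_k=(k+5)!/(s_k\Lambda_k)&\quad\text{in case (SH)},\\[1ex]
\delta_k=1/\Lambda_k,& s_k=2^{-k},&\ep_k=\ep_0&
\quad\text{in case (WH)}.
\end{array}
\]
Let $\mu_k$ and $\nu_k$ be given by Lemma~\ref{lem:hill}(2) with
$\ep=\ep_k$, and let
\[
\Omega_k=\frac{(k+5)!}{\ep_ks_k},\qquad \Gamma_k=\mu_k\Omega_k,\qquad
\eta_k=\frac{\nu_k\Omega_k}{\sqrt{\delta_k}},\qquad
R_k=\sqrt{\delta_k}\,s_k.
\]
In the interval $I_k=[s_{k+1},s_k]$, waves of wave number $\eta_k$
will grow at the rate $\Gamma_k$ until they reach the size $\kappa_k$.
In both cases $s_{k+1}\leq s_k/2$, and
\begin{equation}\label{param}
\begin{gathered}
\Omega_k\leq\Lambda_k,\qquad \eta_k\leq\Lambda_k^2,\qquad
(k+5)!\leq\Gamma_ks_k\leq C(k+5)!,\\
R_k\geq\Lambda_k^{-1},\qquad R_{k+1}\leq\Lambda_k^{-\sqrt k}.
\end{gathered}
\end{equation}

Set $\tau_k=s_{k+1}+1/(k\Omega_k)$, and consider the solution of
\[
\psi''+\nu_k^2\Omega_k^2\psi=0,\qquad \psi(\tau_k)=1,\quad
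\psi'(\tau_k)=-\Omega_k.
\]
The vector $(\psi,\psi'/(\nu_k\Omega_k))$ rotates with angular speed
$\nu_k\Omega_k$, and $\Omega_ks_k\to+\infty$. We can therefore fix
$\theta_k\in[5s_k/8,3s_k/4]$ such that, at time $\theta_k$, this
vector is an eigenvector of $M(\ep_k,\nu_k)$ for the eigenvalue of
modulus $e^{-\pi\mu_k}$.

\paragraph{\emph{\textmd{Definition and properties of $c$}}}
Let $\chi(z)=e^{-1/z}/(e^{-1/z}+e^{-1/(1-z)})$ for $0<z<1$. Given
integers
\[
0\leq N_k\leq\overline N_k:=\lfloor\Omega_ks_k/(8\pi)\rfloor,
\]
we define $c$ in $I_k$ by
\[
c(s)=\begin{cases}
\delta_{k+1}+(\delta_k-\delta_{k+1})\chi\big(k\Omega_k(s-s_{k+1})\big)
&\text{if }s_{k+1}\leq s\leq\tau_k,\\
\delta_k\,b\big(\ep_k,\Omega_k(s-\theta_k)\big)
&\text{if }\theta_k\leq s\leq\theta_k+\pi N_k/\Omega_k,\\
\delta_k&\text{elsewhere in }I_k.
\end{cases}
\]
We call $[s_{k+1},\tau_k]$ the \emph{ramp}. For $s\geq s_{k_0}$ we set
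$c=\delta_{k_0}$. For $s\leq0$ we set $c=1$ in case (SH), and
$c(s)=e^{1/s}$, with $c(0)=0$, in case (WH).

Every choice of the $N_k$ gives the regularity stated in
Proposition~\ref{prop:main}. In case (SH) the function $c-1$ vanishes
at each $s_k$. In $I_k$ it is $O(\ep_k)$, and its derivative is
$O(\ep_k\Omega_k)$. It is therefore enough to note that
$\ep_k\Omega_k^\alpha\to0$ for every $\alpha<1$.

In case (WH), Cauchy's estimates give
$|\chi^{(r)}|\leq C_\vartheta^r(r!)^2\chi^{1-\vartheta}$, and the same
bound for $e^{1/s}$. Since $c\geq\delta_k\chi$ on the ramp and
$c\geq\delta_k/2$ after it, in $I_k$ we obtain
\[
|c^{(r)}|\leq C_\vartheta^r(r!)^2\,\delta_k^{\vartheta}(k\Omega_k)^r
c^{1-\vartheta}.
\]
Now \eqref{gevrey} follows from $k\Omega_k\leq C(k!)^2$ and
$\sup_{x>0}e^{-\vartheta x}x^{2r}\leq C_\vartheta^r(r!)^2$.

\subsection{A priori estimates}\label{sec:est}

From now on solutions are smooth, radial, compactly supported in $y$,
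and satisfy $\int\sigma=0$.

Let $s\in I_k$ and $|w|\leq\Lambda_{k+1}^{-3}$. Then
$\Lambda_{k+1}^{-1}\leq c(s)\leq3\delta_k/2$, and the argument of $c$
in \eqref{q} differs from $s$ by at most $C\Lambda_{k+1}^{-3}$. The
$r$-th derivative of $c$ at that point is
$O((k\Omega_k)^r)$, so each derivative of $q$ is bounded by
$C\Lambda_{k+1}$. Taylor's formula gives $q=(1+o(1))c$ and
\[
V=\big(\tfrac12+o(1)\big)c\,\sigma^2,\qquad
\Pi=\frac{2c+(1+s)c'}{2d}\,\sigma^2+o(1)\,c\,\sigma^2.
\]
The characteristic speeds are thus at most $2\sqrt{\delta_k}$.
Moreover, by Lemma~\ref{lem:virial},
\begin{equation}\label{en}
\begin{gathered}
E=\big(\tfrac12+o(1)\big)\int(c\sigma^2+|m|^2),\qquad
E'=\tfrac12c'\|\sigma\|_2^2+o(1)E,\\
|S|\leq C\big(|m|^2+(c+|c'|)\sigma^2\big).
\end{gathered}
\end{equation}
We record three consequences, valid while
$\|w\|_\infty\leq\Lambda_{k+1}^{-3}$.
\begin{itemize}
\item[(E1)] Where $c$ is constant, $E$ changes by a factor $1+o(1)$.
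Within one period of the oscillation it grows at most by a factor $2$,
provided that $\ep_0$ is small enough.
\item[(E2)] On the ramp $c'\geq0$. Hence $E(s)\leq2E(\tau_k)$ and
$E(s)\leq C\Lambda_{k+1}^2E(s_{k+1})$ there. By integrating the
formula for $E'$ we also get
$\int_{s_{k+1}}^{\tau_k}\|S\|_1\,ds\leq CE(\tau_k)$.
\item[(E3)] In $[\tau_k,s_k]$ we have
$|S|\leq C\Gamma_k(\delta_k\sigma^2+|m|^2)$. In $[\tau_k,\theta_k]$
the factor $\Gamma_k$ can be omitted.
\end{itemize}

The next lemma says that the oscillations do not amplify high
frequencies. Let $\ell_0=\lfloor d/2\rfloor+2$, so that
$H^{\ell_0}\subset W^{1,\infty}$.

\begin{lemma}\label{lem:sob}
For every integer $\ell\geq\ell_0$ there exist $a_\ell\geq3$ and
$k_\ell$ with the following property. If $k\geq k_\ell$, and $w$ is a
solution in $[s_{k+1},\bar s]\subseteq I_k$ with
$\|w\|_{W^{1,\infty}}\leq\Lambda_{k+1}^{-a_\ell}$, then
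\[
\|w(\bar s)\|_{H^\ell}\leq\Lambda_{k+1}^{a_\ell}
\Big(\|w(s_{k+1})\|_{H^\ell}+\sup_{[s_{k+1},\bar s]}\|w\|_2\Big).
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_{k+1}$. We use the unknowns $(\sigma,v)$, whose
Sobolev norms are equivalent to those of $w$. They satisfy
\[
\sigma_s+v\cdot\nabla\sigma+(1+\sigma)\dv v=0,\qquad
v_s+v\cdot\nabla v+\frac q{1+\sigma}\nabla\sigma=0.
\]
Set $X=\|\nabla^\ell\sigma\|_2^2$, $Y=\|\nabla^\ell v\|_2^2$, and
\[
H=\int\frac q{1+\sigma}|\nabla^\ell\sigma|^2
+(1+\sigma)|\nabla^\ell v|^2,\qquad
Z=\int\nabla^{\ell-1}\sigma\cdot\nabla^{\ell-1}\dv v.
\]
Let $\mathcal R$ stand for any term bounded by
$\Lambda^C\|w\|_{W^{1,\infty}}(X+Y)$. Integration by parts and Moser's
estimates give
\[
H=cX+Y+\mathcal R,\qquad H'=c'X+\mathcal R,\qquad Z'=cX-Y+\mathcal R.
\]
In the last identity we used that $v$ is a gradient, so that
$\|\nabla^{\ell-1}\dv v\|_2^2=Y$. With $\beta=c'/(2c^{3/2})$ it
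follows that
\[
(c^{-1/2}H-\beta Z)'=-\beta'Z+\mathcal R.
\]
By interpolation $|Z|\leq C(X+Y)^{1-1/(2\ell)}\|\sigma\|_2^{1/\ell}$.
Young's inequality then gives
\[
(|\beta|+|\beta'|)|Z|\leq\Lambda^{-2}(X+Y)+D,\qquad
D:=\Lambda^C\sup_{[s_{k+1},\bar s]}\|\sigma\|_2^2.
\]
If $a_\ell$ is large, then $|\mathcal R|\leq\Lambda^{-2}(X+Y)$. The
function $\Psi=c^{-1/2}H-\beta Z+2D$ therefore satisfies
$\Psi\geq\Lambda^{-1}(X+Y)+D$ and $\Psi'\leq\Psi$. We conclude by
Gronwall's lemma, enlarging $a_\ell$ if necessary.
\end{proof}

\subsection{Transfer to lower frequencies}\label{sec:ampl}

Fix a radial function $\zeta\geq0$ in $C_c^\infty(B_1)$, not
identically zero. For $n>k_0$ we solve \eqref{sys} forward from time
$s_n$, with data
\begin{equation}\label{datan}
\sigma(s_n,y)=0,\qquad m(s_n,y)=-A_n\nabla\big[\zeta(y/R_n)\big],
\end{equation}
where $A_n>0$ is chosen so that $E(s_n)=\kappa_n^2$. Then $A_n$ is a
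constant multiple of $\kappa_nR_n^{1-d/2}$. By \eqref{param}, for
$n$ large depending on $\ell$,
\begin{equation}\label{datan2}
J(s_n)=dA_nR_n^d\int\zeta\geq4E(s_n),\qquad
\|w(s_n)\|_{H^\ell}\leq\Lambda_{n+1}\kappa_n.
\end{equation}

\begin{prop}\label{prop:ind}
Let $a=a_{\ell_0}$. For every $n>k_0$ the integers $N_k$, with
$k_0\leq k<n$, can be chosen so that the solution of \eqref{sys},
\eqref{datan} exists in $[s_n,s_{k_0}]$, and in each $I_k$ it
satisfies
\begin{equation}\label{ind}
E\leq3\kappa_k^2,\qquad E(s_k)\geq\kappa_k^2/2,\qquad
\|w\|_{H^{\ell_0}}\leq\Lambda_{k+1}^{a+1}\kappa_k,\qquad
\operatorname{supp}w\subseteq B_{3R_k}.
\end{equation}
\end{prop}

We argue by induction on decreasing $k$. Conditions \eqref{ind} with
$k=n$ hold at time $s_n$. Suppose that the solution has been
constructed up to time $s_{k+1}$. As long as $E\leq3\kappa_k^2$,
Lemma~\ref{lem:sob} gives
\[
\|w\|_{H^{\ell_0}}\leq\Lambda_{k+1}^a
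\big(\Lambda_{k+2}^{a+1}\kappa_{k+1}+C\Lambda_{k+1}^{1/2}\kappa_k\big)
\leq\Lambda_{k+1}^{a+1}\kappa_k.
\]
This is far below the smallness required in section~\ref{sec:est}. By
a continuity argument, for any $N_k$ the solution exists in $I_k$, and
satisfies this bound, as long as $E\leq3\kappa_k^2$. Its support lies
in the ball of radius
\begin{equation}\label{supp}
3R_{k+1}+2\sqrt{\delta_k}\,(s-s_{k+1})\leq\min\{3R_k,3s\}.
\end{equation}
It remains to show that the energy can be raised to $\kappa_k^2$.

\begin{lemma}\label{lem:ampl}
In this situation take $N_k=\overline N_k$, and let
$\bar\theta=\theta_k+\pi\overline N_k/\Omega_k$. Then the bound
$E\leq3\kappa_k^2$ cannot hold in the whole of
$[s_{k+1},\bar\theta]$.
\end{lemma}

\begin{proof}
Assume that it does. We drop the index $k$ from $\Lambda$, $\kappa$,
$\delta$, $\Omega$, $\Gamma$, $\eta$, $\tau$, $\theta$, and we set
$L=\Lambda_{k+2}$. For every fixed $C$ we have
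\[
L^C\kappa=o(1),\qquad \Lambda^CR_{k+1}=o(1).
\]
By \eqref{supp}, on the ramp $w$ is supported in $B_r$, where
$r=3\sqrt\delta/(k\Omega)$. Note that $\eta r=o(1)$.

\medskip
\noindent\emph{Step 1: the virial controls the past.}
Lemma~\ref{lem:virial} and \eqref{datan2} give
\begin{equation}\label{Jpos}
J(s)\geq E(s)+\tfrac12J(s_n)>0.
\end{equation}
Set $J_0=J(\tau)$. From \eqref{Jpos}, (E2) and the bound
$J_0\leq C\|m(\tau)\|_2$ we get
\begin{equation}\label{J0}
\kappa_{k+1}^2/4\leq E(\tau)\leq J_0\leq L\kappa_{k+1}.
\end{equation}
For $k<j<n$, (E2) and (E3) give
$\int_{I_j}\|S\|_1\leq C(j+5)!\,\kappa_j^2$. The sum over $j$ is at
most $C(k+6)!\,\kappa_{k+1}^2$. Hence
\begin{equation}\label{past}
\int_{s_n}^{s_{k+1}}\|S\|_1\,ds\leq\Lambda J_0,\qquad
\int_{s_{k+1}}^{\tau}\|S\|_1\,ds\leq CJ_0.
\end{equation}

\noindent\emph{Step 2: emission of a long wave.}
Let $\psi$ solve $\psi''+\eta^2c(s)\psi=0$ in $[s_n,\bar\theta]$, with
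$\psi(\tau)=1$ and $\psi'(\tau)=-\Omega$. The Fourier transform
$\hat\sigma(s,\xi)=\int\sigma e^{-i\xi\cdot y}dy$ is real and radial.
We evaluate it at $|\xi|=\eta$, and we set
\[
W=\eta^{-2}(\hat\sigma\psi'-\hat\sigma_s\psi).
\]
Averaging the Fourier transform of \eqref{wave} over the sphere
$|\xi|=\eta$, we find
\begin{equation}\label{W}
W'(s)=\psi(s)\int S(s,y):K(\eta y)\,dy,
\end{equation}
where $K(z)$ is the mean of $\omega\otimes\omega\,\cos(\omega\cdot z)$
over unit vectors $\omega$. The matrix $K$ is bounded, and
\begin{equation}\label{K}
K(z)=I/d+O(|z|),\qquad K(z)\to0\quad\text{as }|z|\to+\infty.
\end{equation}
The second property follows from the Riemann--Lebesgue lemma. It is
here that we need $d\geq2$.

We claim that $-\Omega\leq\psi'\leq0$ in $[s_n,\tau]$. Going backward
from $\tau$, as long as this is true we have $1\leq\psi\leq2$ on the
ramp and $1\leq\psi\leq2\Omega$ before it. Therefore
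\[
0\leq\psi'(s)+\Omega=\eta^2\int_s^\tau c\psi
\leq\frac{2\eta^2\delta}{k\Omega}+C\eta^2\Omega R_{k+1}=o(\Omega),
\]
and the claim follows.

From \eqref{datan} we have
$W(s_n)=d^{-1}\psi(s_n)J(s_n)(1+O(\eta R_n))$. We integrate \eqref{W},
using \eqref{K}, \eqref{past}, the bound $J(s_n)\leq2J_0$, and the
identity $J'=\int\tr S$. We obtain
\[
W(\tau)=\frac1d\Big(\psi(s_n)J(s_n)+\int_{s_n}^\tau\psi J'\Big)
+O\big(\Omega\eta R_{k+1}\Lambda J_0+\eta rJ_0\big).
\]
The expression in parentheses equals $J_0-\int\psi'J$, which is at
least $J_0$ by \eqref{Jpos}. Thus
\begin{equation}\label{seed}
W(\tau)\geq\big(1/d-o(1)\big)J_0.
\end{equation}

\noindent\emph{Step 3: low frequencies at time $\tau$.}
Let $|\xi|\leq\Lambda^3$. In $[s_n,s_{k+1}]$ the function
$F=\sqrt{\delta_{k+1}}\,|\hat\sigma|+|\hat m|$ satisfies
\[
F'\leq2\sqrt{\delta_{k+1}}\,|\xi|F+|\xi|\,\|S\|_1,\qquad
F(s_n)\leq|\xi|J(s_n),
\]
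and $\sqrt{\delta_{k+1}}\,|\xi|s_{k+1}=o(1)$. On the ramp the function
$\widetilde F=(c|\hat\sigma|^2+|\hat m|^2)^{1/2}$ satisfies
$\widetilde F'\leq c'\widetilde F/(2c)+|\xi|\,\|S\|_1$. By
\eqref{past} we conclude that
\begin{equation}\label{low}
|\hat w(\tau,\xi)|\leq L^CJ_0\qquad\text{for }|\xi|\leq\Lambda^3.
\end{equation}

\noindent\emph{Step 4: upper bound for the growth.}
For $s\in[\tau,\bar\theta]$ set
\[
\|w\|_*^2=\int(\delta\sigma^2+|m|^2),\qquad
G(s)=\exp\big(\Gamma(s-\theta)^+\big).
\]
Here $\|w\|_*^2$ is comparable to $E$. Consider \eqref{sys} with
$S=0$, acting on radial data. In the variable $z=\Omega(s-\theta)$,
the mode $\xi$ obeys \eqref{hill} with
$\nu=\sqrt\delta\,|\xi|/\Omega$, where $b$ is replaced by $1$ for
$z<0$. Also $|\hat\sigma_s|=|\xi|\,|\hat m|$. By Lemma~\ref{lem:hill}(3),
the propagator from $s'$ to $s\geq s'$ has norm at most $LG(s)/G(s')$
with respect to $\|\cdot\|_*$. On frequencies $|\xi|\geq\Lambda^3$ we
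have $\nu\geq\Lambda\geq\overline N_k$, so its norm is at most $C$ by
Lemma~\ref{lem:hill}(1).

Let $w_{\rm lin}$ be the linear solution that equals $w$ at time
$\tau$. By \eqref{J0} and \eqref{low},
\[
\|w_{\rm lin}(s)\|_*\leq C\sqrt{J_0}+L^CJ_0G(s).
\]
Let $Q(s)=\sup_{[\tau,s]}\|w\|_*$, so that $Q\leq C\kappa$. From
Lemma~\ref{lem:sob}, the induction hypothesis, (E2) and \eqref{J0} we
get
\[
\|\dv S(s)\|_2\leq L^C\|w(s)\|_{H^{\ell_0}}^2\leq L^C(J_0+Q(s)^2).
\]
Duhamel's formula then gives $\|w-w_{\rm lin}\|_*\leq U$ and
$Q\leq C_1\sqrt{J_0}+U$, where $C_1$ is a constant and
\[
U(s)=L^CG(s)\Big(J_0+\int_\tau^s\frac{Q^2}{G}\Big).
\]
At each time either $Q\leq2C_1\sqrt{J_0}$ or $Q\leq2U$. Hence
$Q^2\leq CJ_0+C\kappa U$. Since $L^C\kappa=o(1)$, Gronwall's lemma
applied to $U/G$ gives $U\leq L^CJ_0G$. In conclusion,
\begin{equation}\label{upper}
\|w-w_{\rm lin}\|_*\leq L^CJ_0G,\qquad
\|w\|_*^2\leq CJ_0+L^C\kappa J_0G.
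\end{equation}
The use of the fastest growing mode to close such estimates is a
familiar device in the theory of nonlinear instability \cite{gs}.

\medskip
\noindent\emph{Step 5: the short wave cannot cancel the long one.}
By the choice of $\theta$, in $[\tau,\bar\theta]$ we have
$|\psi|+|\psi'|/\Omega\leq C/G$. By \eqref{param},
\[
G(\bar\theta)\geq\exp\big((k+5)!/10\big)=\kappa_{k+1}^{-(k+5)/10}.
\]
Therefore $|W(\bar\theta)|\leq L^C\kappa/G(\bar\theta)=o(J_0)$, thanks
to \eqref{J0}. From \eqref{W} we deduce that
\begin{equation}\label{final}
W(\tau)\leq o(J_0)+C\int_\tau^{\bar\theta}\frac1{G(s)}
\int|S|\,|K(\eta y)|\,dy\,ds.
\end{equation}
Fix $A>0$, and split the time integral at $\theta$ and
$\theta+A/\Gamma$. By (E3) and \eqref{upper}, the interval
$[\tau,\theta]$ contributes at most $Cs_kJ_0=o(J_0)$. The interval
$[\theta+A/\Gamma,\bar\theta]$ contributes at most
$(Ce^{-A}+o(1))J_0$, with $C$ independent of $A$.

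It remains to consider $[\theta,\theta+A/\Gamma]$, where $G\leq e^A$
and $\|w\|_*^2\leq CJ_0$. Let $D=\sqrt\delta\,(\theta-\tau)$. Since
$D\geq R_k/10$, we have $\eta D\to+\infty$ and $r/D\to0$. By \eqref{K}
and (E3), the region $|y|\geq D/4$ contributes $o(J_0)$.

In $[\tau,\theta]$ each component of $w_{\rm lin}$ solves the wave
equation with constant speed $\sqrt\delta$, with data supported in
$B_r$. The first derivatives of the fundamental solution of the wave
equation are smooth inside the light cone, and homogeneous of degree
$-d$. It follows that in $B_{D/2}$, at time $\theta$,
\[
\sqrt\delta\,|\sigma_{\rm lin}|+|m_{\rm lin}|
\leq CD^{-d}r^{d/2}\|w(\tau)\|_*.
\]
The energy of $w_{\rm lin}(\theta)$ in $B_{D/2}$ is thus at most
$C(r/D)^dJ_0=o(J_0)$. During the following time $A/\Gamma$, linear
waves travel at most the distance $2\sqrt\delta A/\Gamma=o(D)$, and
$\int|c'|/c\leq CA$. By the energy inequality in a truncated cone, the
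energy of $w_{\rm lin}$ in $B_{D/4}$ remains $o(J_0)$. The same is
true for $w$, because
$\|w-w_{\rm lin}\|_*^2\leq L^Ce^{2A}J_0^2=o(J_0)$ by \eqref{upper} and
\eqref{J0}. So the region $|y|\leq D/4$ also contributes $o(J_0)$.

We have proved that $W(\tau)\leq(Ce^{-A}+o(1))J_0$. If we choose first
$A$ and then $k_0$ large enough, this contradicts \eqref{seed}.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:ind}]
Take provisionally $N_k=\overline N_k$. By (E1) and (E2) we have
$E<\kappa_k^2$ up to time $\theta_k$. If $E<\kappa_k^2$ at the
beginning of a period, then $E\leq2\kappa_k^2$ throughout that period.
By Lemma~\ref{lem:ampl} there is a first period at the end of which
$E\geq\kappa_k^2$. We let $N_k$ be its number.

This change does not affect the solution up to time
$\theta_k+\pi N_k/\Omega_k$. Indeed $c=\delta_k$ within distance
$1/(C\Omega_k)$ of that time for both choices, while the argument of
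$c$ in \eqref{q} differs from $s$ by at most $C\Lambda_{k+1}^{-3}$.
For the same reason, the later choice of $N_j$ with $j<k$ has no
effect in $I_k$. In the rest of $I_k$ the coefficient is constant, and
(E1) gives the first two conditions in \eqref{ind}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Let $w^{(n)}$ and $N_k^{(n)}$ be given by
Proposition~\ref{prop:ind}. Fix $\ell\geq\ell_0$. By \eqref{ind}, the
smallness assumption of Lemma~\ref{lem:sob} holds for all $k$ beyond a
threshold that depends only on $\ell$. Starting from \eqref{datan2},
induction on decreasing $k$ gives, for these $k$ and all $n>k$,
\begin{equation}\label{high}
\|w^{(n)}\|_{H^\ell}\leq\Lambda_{k+1}^{a_\ell+1}\kappa_k
\qquad\text{in }I_k.
\end{equation}
In the finitely many remaining intervals the $W^{1,\infty}$ norm is
bounded, so the classical theory bounds the $H^\ell$ norm
independently of $n$. Time derivatives are estimated through the
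equation.

Each $N_k^{(n)}$ takes finitely many values. Along a subsequence it is
therefore eventually equal to some $N_k$, for every $k$. Let $c$ be
the coefficient defined by these $N_k$, and let $s_*=s_{k_0}$. Along a
further subsequence $w^{(n)}$ converges, with all its derivatives and
locally uniformly in $s>0$, to a radial solution $w$ of \eqref{sys}
with this coefficient.

By \eqref{high} and the equation, every space-time derivative of $w$
is bounded in $I_k$ by $\Lambda_{k+1}^C\kappa_k$ for large $k$. This
bound tends to zero. Hence $w$, extended by $w(0)=0$, is of class
$C^\infty$ up to $s=0$, and solves \eqref{sys} there too. The support
property follows from \eqref{supp}. Finally
$E(s_k)\geq\kappa_k^2/2$, and by \eqref{en} the ratio $|E'|/E$ is
bounded in each $I_k$. Thus $w(s)\neq0$ for every $s>0$. \qed

\subsection{Proof of Theorem~\ref{thm:sh} and Theorem~\ref{thm:wh}}

Take $c$ and $w$ from Proposition~\ref{prop:main}, and define $p$ by
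\eqref{pc}. Statement (i) of both theorems follows from the properties
of $c$.

System \eqref{sys} is invariant under translations in $y$. For
$|y_0|\leq1/8$ we insert $w(s,y-y_0)$ in \eqref{change}. We obtain a
smooth solution of \eqref{euler} with data $(1,-x)$. It differs from
\eqref{unif} at every small positive time, and only in the set
$|x-(1-t)y_0|\leq3t$. Distinct points $y_0$ therefore give distinct
solutions. Taking $T_0<1/8$ small enough, we have proved
Theorem~\ref{thm:sh}.

In case (WH), Proposition~\ref{prop:back} below provides a smooth
solution that equals $(1,0)$ outside a ball and equals \eqref{unif} in
$B_{1/2}$. Inside $B_{1/2}$ we replace it by any of the solutions just
constructed. This proves Theorem~\ref{thm:wh}. \qed

\appendix
\section{A compactly supported compression}\label{app}

In case (WH) the classical existence theorem does not apply. We use
Gevrey estimates, with an energy regularized according to the order of
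differentiation. For linear equations such approximate energies go
back to \cite{dgcs,cjs83}.

\begin{prop}\label{prop:back}
Let $p$ be given by \eqref{pc}, with $c$ as in {\rm(WH)}. Let $u_0$ be
a compactly supported field of Gevrey class $2$ with $u_0(x)=-x$ in
$B_1$. For small $T_0$ there is a smooth solution with data $(1,u_0)$
that equals $(1,0)$ outside a fixed ball, and equals \eqref{unif} in
$B_{1/2}$.
\end{prop}

\begin{proof}
Set $z=\log\rho$ and $g(z)=p'(e^z)$, and let $h$ be a primitive of
$g$. By \eqref{gevrey} and Fa\`a di Bruno's formula,
\begin{equation}\label{g}
|g^{(r)}(z)|\leq C^r(r!)^4g(z)^{17/18}\qquad
\text{for }r\geq1,\ |z|\leq1/2.
\end{equation}
For $\iota\in(0,1]$ we solve the Euler system with pressure
$p+\iota\rho$, namely
\[
D_tz+\dv u=0,\qquad D_tu+(g(z)+\iota)\nabla z=0,\qquad
D_t=\partial_t+u\cdot\nabla.
\]
The classical theory applies to this system. For $j=|\alpha|\geq1$ set
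\[
Q_j=g(z)+\max\{\iota,j^{-18}\},\qquad
E_\alpha^2=\int Q_j|\partial^\alpha z|^2+|\partial^\alpha u|^2,\qquad
F_j=(b_0e^{\lambda t})^j(j!)^9.
\]
We choose $b_0$ so that $E_\alpha(0)\leq F_j(0)$ for all $\alpha$, and
we take $T_0\leq1/\lambda$. Fix an integer
$j_0\geq\max\{\iota^{-1/18},2d+1\}$, and assume that in some time
interval
\begin{equation}\label{boot}
|z|\leq1/2,\qquad E_\alpha\leq2F_j\quad\text{for }1\leq j\leq j_0.
\end{equation}
The constants below may depend on $b_0$, but not on $\lambda$,
$\iota$, $j$, $j_0$. Since $Q_j\geq j^{-18}$, Sobolev's embedding
gives $\|\partial^\alpha(z,u)\|_\infty\leq Cj^CF_j$ for
$1\leq j\leq j_0-d$.

\medskip
\noindent\emph{The energy inequality.}
By \eqref{g} we have $|D_tQ_j|\leq CjQ_j$ and
$|\nabla g(z)|\leq CQ_j^{1/2}$. When we differentiate $E_\alpha^2$ and
integrate by parts, the only term with $j+1$ derivatives that survives
is
\[
-2\int(Q_j-g-\iota)\,\partial^\alpha z\,\dv\partial^\alpha u.
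\]
It vanishes for $j=j_0$. For $j<j_0$ it is bounded by
$Cj^{-9}F_{j+1}E_\alpha\leq CF_jE_\alpha$. Therefore
$E_\alpha'\leq CjF_j+C\mathcal K_\alpha$, where
\[
\mathcal K_\alpha=\|Q_j^{1/2}[\partial^\alpha,u\cdot\nabla]z\|_2
+\|[\partial^\alpha,u\cdot\nabla]u\|_2
+\|\partial^\alpha\nabla h(z)-g(z)\nabla\partial^\alpha z\|_2.
\]

\noindent\emph{The commutators.}
The three terms are sums of products of $r\geq2$ derivatives of $z$ or
$u$, whose orders $j_1,\dots,j_r\geq1$ add up to $j+1$. Let
$P=(j+1)!/(j_1!\cdots j_r!)$. For given orders, the numerical
coefficients add up to at most $CP/r!$. In the third term the product
is multiplied by $g^{(r-1)}(z)$, which is bounded by
$C^r(r!)^4g^{1/2}$.

We estimate one factor of highest order $j_*$ in $L^2$. If it is a
derivative of $z$, it comes with the weight $Q_j^{1/2}$ or $g^{1/2}$,
and both are at most $Q_{j_*}^{1/2}$. The other factors have order at
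most $(j+1)/2\leq j_0-d$, and we estimate them in $L^\infty$. Since
$\prod F_{j_i}=P^{-9}F_{j+1}$, we get
\[
\mathcal K_\alpha\leq F_{j+1}\sum_{r\geq2}C^r(r!)^3
\sum_{j_1+\dots+j_r=j+1}P^{-8}\,{\prod}'j_i^C,
\]
where the prime means that the factor of order $j_*$ is omitted.

Let $e=j+1-j_*$. Then
\[
P\geq(j+1)(r-1)!,\qquad P\geq(j+1)(3/2)^{e-1}.
\]
The first inequality follows from $P=\binom{j+1}{e}\,e!/\prod'j_i!$.
For the second one, write $P=(j_*+1)\cdots(j_*+e)/\prod'j_i!$ and
arrange the $e$ factors of the denominator in increasing order. The
first is $1$, and the $(i+1)$-th is at most
$\min\{i+1,j_*\}\leq\frac23(j_*+i)$. Consequently
\[
P^{-8}\leq(j+1)^{-8}\,((r-1)!)^{-4}\,(2/3)^{4(e-1)}.
\]
Summing first over the orders and then over $r$, we obtain
$\mathcal K_\alpha\leq C(j+1)^{-8}F_{j+1}\leq CjF_j$.

\medskip
\noindent\emph{Conclusion.}
We have shown that $E_\alpha'\leq CjF_j$, while $F_j'=\lambda jF_j$.
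If $\lambda\geq C$, then $E_\alpha\leq F_j$. Moreover
$|D_tz|+|D_tu|\leq C$, so that $u$ is bounded and $|z|\leq1/4$ for
small $T_0$. This improves \eqref{boot}. The regularized solutions
therefore exist in a common interval $[0,T_0]$, with all derivatives
bounded independently of $\iota$.

Their characteristic speeds are bounded too. After reducing $T_0$,
they equal $(1,0)$ outside a fixed ball. They also equal \eqref{unif}
in $B_{1/2}$, because \eqref{unif} is a solution for every pressure
law. A limit as $\iota\to0$ is the required solution.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{bds} \textsc{Y.~Brenier, C.~De Lellis, L.~Sz\'ekelyhidi Jr.};
Weak-strong uniqueness for measure-valued solutions, \emph{Comm. Math.
Phys.} \textbf{305} (2011), 351--361.

\bibitem{cha} \textsc{N.~Chaudhuri}; On weak-strong uniqueness for
compressible Navier--Stokes system with general pressure laws,
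arXiv:1811.08957.

\bibitem{cdk} \textsc{E.~Chiodaroli, C.~De Lellis, O.~Kreml}; Global
ill-posedness of the isentropic system of gas dynamics, \emph{Comm.
Pure Appl. Math.} \textbf{68} (2015), 1157--1190.

\bibitem{ckms} \textsc{E.~Chiodaroli, O.~Kreml, V.~M\'acha,
S.~Schwarzacher}; Non-uniqueness of admissible weak solutions to the
compressible Euler equations with smooth initial data,
arXiv:1812.09917.

\bibitem{cp} \textsc{M.~P.~Coiculescu, S.~Palasek}; Non-uniqueness of
smooth solutions of the Navier--Stokes equations from critical data,
arXiv:2503.14699.

\bibitem{dgcs} \textsc{F.~Colombini, E.~De Giorgi, S.~Spagnolo}; Sur
les \'equations hyperboliques avec des coefficients qui ne d\'ependent
que du temps, \emph{Ann. Scuola Norm. Sup. Pisa} (4) \textbf{6}
(1979), 511--559.

\bibitem{cjs83} \textsc{F.~Colombini, E.~Jannelli, S.~Spagnolo};
Well-posedness in the Gevrey classes of the Cauchy problem for a
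non-strictly hyperbolic equation with coefficients depending on time,
\emph{Ann. Scuola Norm. Sup. Pisa} (4) \textbf{10} (1983), 291--312.

\bibitem{cjs87} \textsc{F.~Colombini, E.~Jannelli, S.~Spagnolo};
Non-uniqueness in hyperbolic Cauchy problems, \emph{Ann. of Math.}
\textbf{126} (1987), 495--524.

\bibitem{cs} \textsc{F.~Colombini, S.~Spagnolo}; An example of a
weakly hyperbolic Cauchy problem not well posed in $C^\infty$,
\emph{Acta Math.} \textbf{148} (1982), 243--253.

\bibitem{daf} \textsc{C.~M.~Dafermos}; The second law of
thermodynamics and stability, \emph{Arch. Rational Mech. Anal.}
\textbf{70} (1979), 167--179.

\bibitem{ds} \textsc{C.~De Lellis, L.~Sz\'ekelyhidi Jr.}; On
admissibility criteria for weak solutions of the Euler equations,
\emph{Arch. Ration. Mech. Anal.} \textbf{195} (2010), 225--260.

\bibitem{dip} \textsc{R.~J.~DiPerna}; Uniqueness of solutions to
hyperbolic conservation laws, \emph{Indiana Univ. Math. J.}
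\textbf{28} (1979), 137--188.

\bibitem{fei} \textsc{E.~Feireisl}; On weak-strong uniqueness for the
compressible Navier--Stokes system with non-monotone pressure law,
arXiv:1806.08924.

\bibitem{gg} \textsc{M.~Ghisi, M.~Gobbino}; Derivative loss for
Kirchhoff equations with non-Lipschitz nonlinear term,
arXiv:0805.0244.

\bibitem{gjw} \textsc{S.~S.~Ghoshal, A.~Jana, E.~Wiedemann};
Weak-strong uniqueness for the isentropic Euler equations with
possible vacuum, arXiv:2103.16560.

\bibitem{gk} \textsc{V.~Giri, H.~Kwon}; On non-uniqueness of
continuous entropy solutions to the isentropic compressible Euler
equations, arXiv:2109.12165.

\bibitem{gs} \textsc{Y.~Guo, W.~A.~Strauss}; Instability of periodic
BGK equilibria, \emph{Comm. Pure Appl. Math.} \textbf{48} (1995),
861--894.

\bibitem{majda} \textsc{A.~Majda}; \emph{Compressible fluid flow and
systems of conservation laws in several space variables}, Springer,
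New York, 1984.

\bibitem{met} \textsc{G.~M\'etivier}; Counterexamples to Holmgren's
uniqueness for analytic non linear Cauchy problems, \emph{Invent.
Math.} \textbf{112} (1993), 217--222.

\bibitem{serre} \textsc{D.~Serre}; Solutions classiques globales des
\'equations d'Euler pour un fluide parfait compressible, \emph{Ann.
Inst. Fourier} \textbf{47} (1997), 139--153.

\bibitem{serrin} \textsc{J.~Serrin}; On the uniqueness of compressible
fluid motions, \emph{Arch. Rational Mech. Anal.} \textbf{3} (1959),
271--288.

\bibitem{sid} \textsc{T.~C.~Sideris}; Formation of singularities in
three-dimensional compressible fluids, \emph{Comm. Math. Phys.}
\textbf{101} (1985), 475--485.

\bibitem{wied} \textsc{E.~Wiedemann}; Weak-strong uniqueness in fluid
dynamics, arXiv:1705.04220.
\end{thebibliography}

\end{document}
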